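\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Selection of steady bubbles by surface tension]{Existence and Selection of Taylor--Saffman Bubbles by Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When surface tension is neglected, a Hele-Shaw bubble can translate at any speed $U$ larger than the speed $V$ of the ambient fluid. Numerical and formal work going back to the 1980s indicates that a small surface tension $\sigma$ leaves discrete families of bubbles, along each of which $U\to2V$ as $\sigma\to0$. We prove that such families exist. In a channel of half-width one, for any prescribed area and each integer $n$ with $n_0\le n\le c\sigma^{-1/2}$, there is a convex bubble with $(2V/U-1)^{3/4}\approx\pi(n+\frac47)\sqrt\sigma$. In an unbounded cell there are non-circular bubbles with $2-U/V$ of order $n^4\sigma^2$. A Taylor--Saffman bubble is a smooth limit of symmetric bubbles with surface tension if and only if $U\le2V$. The proofs use no numerical information about Stokes multipliers.
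\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A bubble in a Hele-Shaw cell moves faster than the viscous fluid that carries it. Taylor and Saffman \cite{TS} found in 1959 that, without surface tension, the equations do not say how much faster. For each area there is an exact solution with any speed $U>V$. In an unbounded cell these solutions are ellipses, and $U=2V$ gives the circle.

Tanveer \cite{T86,T87} computed bubbles with surface tension in a channel and found isolated speeds, lying on several branches. Combescot and Dombre \cite{CD} and Tanveer \cite{T89} explained this by formal asymptotics beyond all orders, which predict infinitely many branches with $U\to2V$. For the unbounded cell, Green, Lustri and McCue \cite{GLM,LGM} obtained non-circular branches by computation and by formal exponential asymptotics.

The rigorous theory of bubbles with surface tension has stayed close to the circle. Ye and Tanveer \cite{YT} constructed a near-circular steady bubble in a sufficiently wide channel at fixed surface tension, and stability of round bubbles is studied in \cite{YT,GGPS}. More is known for fingers. Tanveer and Xie \cite{TX,XT} treated finger selection by surface tension, and Xie \cite{X} treated selection by kinetic undercooling. The existence theorems in \cite{XT,X} concern widths near one half, and they assume that a Stokes multiplier has a simple zero, for which they refer to computations. We know of no proof of the selection of bubbles, or of the existence of even one non-circular steady bubble in an unbounded cell.

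In this paper we carry the strategy of \cite{X,XT} over to bubbles and obtain results that are free of numerical hypotheses.

\subsection{Mathematical Formulation}
The bubble has boundary $\Gamma$, is symmetric about the $x$ axis, and moves along that axis. We measure velocities in units of $U$. The velocity potential $\phi$ is harmonic in the fluid and satisfies
\begin{equation}\label{phys}
\begin{gathered}
\partial_n\phi=n_x,\qquad \phi=\sigma\kappa+\text{const}\quad\text{on }\Gamma,\\
\phi_y=0\ \text{ on the walls},\qquad \nabla\phi\to(V/U,0)\ \text{ at infinity}.
\end{gathered}
\end{equation}
Here $n$ is the normal pointing into the fluid, and the curvature $\kappa$ is positive for a convex bubble. The parameter $\sigma$ is the surface tension multiplied by the mobility of the fluid and divided by $U$. It scales as the square of a length. We put
\[
\beta=\frac{2V}{U}-1\in(-1,1),
\]
so that $\beta>0$ means $U<2V$.

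For $0\le p<1$ let $Z(\zeta)=p^{-1}\artanh(p\zeta)$, with $Z=\zeta$ if $p=0$, and let
\[
z_0=Z(\zeta)-\beta Z(1/\zeta),\qquad W_0=-\tfrac12(1-\beta)\big(Z(\zeta)+Z(1/\zeta)\big).
\]
The function $z_0$ maps $|\zeta|>1$, cut along the real rays $|\zeta|\ge1/p$, onto the part of the channel $|y|<\pi/(2p)$ outside the \emph{Taylor--Saffman bubble}. This bubble is an affine image of the strictly convex set $Z(\{|\zeta|<1\})$, and its area is $\pi(1-\beta^2)p^{-2}\artanh p^2$. The value $p=0$ gives the unbounded cell and the ellipse with semi-axes $1-\beta$ and $1+\beta$.

After scaling and translation, every symmetric bubble is described by a map
\[
z=z_0+f,\qquad f=\sum_{n\ge1}c_n\zeta^{-n},\qquad c_n\in\mathbb R,
\]
with $\phi=\re(z+W_0)$. On $|\zeta|=1$ the function $W_0$ is real and $\re(z_0+W_0)=0$. Therefore \eqref{phys} reduces to
\begin{equation}\label{main}
\re f=\sigma\,\Pi\kappa[f]\quad\text{on }|\zeta|=1,\qquad \kappa[f]=\frac{1}{|z'|}\re\Big(1+\frac{\zeta z''}{z'}\Big),
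\end{equation}
where $\Pi$ subtracts the mean in $\theta=\arg\zeta$. Conversely, let $f$ solve \eqref{main} and be small in $C^3$. Then $z$ is univalent by the argument principle, and it describes a strictly convex bubble, which is smooth by elliptic regularity.

\subsection{Notations}
We write $\eps=\sqrt\sigma$. The space $X^s$ consists of the functions $f$ of the above form that lie in $H^s$ on the unit circle. The space $Y^s$ consists of the real even functions in $H^s$ with mean zero. An unmarked norm is the $L^2$ norm on the circle.

\begin{definition}
Let
\begin{equation}\label{mq}
m=\frac{1-p^2\zeta^2}{\zeta^2-p^2},\qquad q_0=1+\frac{2W_0'}{z_0'}=\frac{m+\beta}{1+\beta m},\qquad R_0=q_0^{-1/2},
\end{equation}
and $\chi=\int_1^\zeta q_0^{3/4}\,dz_0$. The branches are positive at $\zeta=1$.
\end{definition}

The first quadrant of $|\zeta|>1$ corresponds to the lower half of the disc $|m|<1$, and there
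\begin{equation}\label{chi}
\chi=\int_m^1\frac{(m+\beta)^{3/4}(1+\beta m)^{1/4}}{2m\sqrt{(m+p^2)(1+p^2m)}}\,dm .
\end{equation}
The zero $m=-\beta$ of $q_0$ on the boundary of this quadrant is the \emph{turning point} $\zeta_c$. We write
\[
\chi_c=\chi(\zeta_c)=K+iJ .
\]
For $0<\beta<p^2$ the turning point lies on the wall, and the residue at $m=0$ gives
\begin{equation}\label{Jwall}
J=\frac{\pi\beta^{3/4}}{2p}.
\end{equation}
For $\beta>p^2$ it lies on the imaginary axis. If $p=0$, an integration by parts gives
\begin{equation}\label{Jplane}
\begin{split}
J&=-\int_0^\beta\frac{d}{dx}\big[(\beta-x)^{3/4}(1-\beta x)^{1/4}\big]\frac{dx}{\sqrt x}\\
&=\frac{\sqrt\pi\,\Gamma(7/4)}{\Gamma(5/4)}\,\beta^{1/4}\big(1+O(\beta^2)\big).
\end{split}
\end{equation}

\begin{definition}
For small $\eta>0$, let $\mathcal P_\eta$ be the set of $(p,\beta)$ such that
\[
p\in\{0\}\cup[\eta,1-\eta],\qquad 0<\beta\le1-\eta,\qquad |\beta-p^2|\ge\eta(\beta+p^2).
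\]
The \emph{index} of $(p,\beta,\sigma)$ is
\[
\mathcal N=\frac{J}{\pi\sqrt\sigma}-\vartheta,\qquad
\vartheta=\begin{cases}4/7,&\beta<p^2,\\ 17/28,&\beta>p^2.\end{cases}
\]
\end{definition}

The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ refer to constants that are uniform in $\eps$ and in $(p,\beta)\in\mathcal P_\eta$. In particular they are uniform as $\beta\to0$.

\subsection{Main Results}
Our first theorem says that the index must be nearly an integer, and that every large integer occurs.

\begin{theorem}\label{T1}
Let $\eta>0$ and $0<\delta<\frac12$, and let $s$ be large enough, depending on $\eta$. There are $n_0$ and $C$ such that the following holds for $(p,\beta)\in\mathcal P_\eta$ and $\sigma>0$.

\emph{(1)} Let $n\ge n_0$ be an integer. On every continuous path of parameters along which $\mathcal N$ runs from $n-\delta$ to $n+\delta$, there is a point with $|\mathcal N-n|<\delta$ at which \eqref{main} has a solution with $\norm f_{H^s}\le C\sigma$.

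\emph{(2)} If $\mathcal N\ge n_0$ and \eqref{main} has a solution with $\norm f_{H^{s+2}}\le1/C$, then $\mathcal N$ is within $\delta$ of an integer.
\end{theorem}

The selection laws follow from it.

\begin{theorem}\label{T2}
Let $\mathcal A>0$ and $0<\delta<\frac12$. There are $n_0$ and $c>0$ such that the following holds for every integer $n\ge n_0$ and every $0<\sigma\le c/n^2$.

\emph{(1)} In the channel $|y|<1$, problem \eqref{phys} has a smooth, convex, symmetric solution of area $\mathcal A$ with
\[
\Big(\frac{2V}{U}-1\Big)^{3/4}=\pi\Big(n+\frac47+\delta'\Big)\sqrt\sigma,\qquad|\delta'|<\delta .
\]

\emph{(2)} In the unbounded cell it has a smooth, convex, non-circular solution of conformal radius one with
\[
J=\pi\Big(n+\frac{17}{28}+\delta'\Big)\sqrt\sigma,\qquad|\delta'|<\delta,
\]
where $J$ is given by \eqref{Jplane}. In particular $2-U/V\asymp n^4\sigma^2$.
\end{theorem}

Thus for each small $\sigma$ there are at least $c'\sigma^{-1/2}$ bubbles with different speeds, and for fixed $n$ we have $U\to2V$ as $\sigma\to0$.

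We call the Taylor--Saffman bubble $(p,\beta)$ a \emph{limit} if there are solutions $f_j$ of \eqref{main} with $\sigma_j\to0^+$, $(p_j,\beta_j)\to(p,\beta)$ and $f_j\to0$ in $C^\infty$. When $p=0$ we require $p_j=0$.

\begin{theorem}\label{T3}
A Taylor--Saffman bubble is a limit if and only if $U\le2V$.
\end{theorem}

The theorems are proved at the end of \S4. As in \cite{X,XT}, the argument has two steps.

(a) We relax the symmetry condition on the axis ahead of the bubble. The resulting Half Problem is formulated in \S2 and solved for every speed in \S3. It contains one extra real unknown $\mu$, and it is the bubble problem when $\mu=0$.

(b) In \S4 we continue the solution analytically to the turning point and find the sign of $\mu$ from an inner equation.

Relaxing a condition at the nose goes back to Vanden-Broeck \cite{VB}, and the nonlinear inner equation to \cite{KS,CDHPP}, where the shift $4/7$ appears formally for fingers. Step (a) uses the commutator and quasimode method of H\"ormander (see \cite[Ch.~12]{Zw}) in place of the complex integral equations of \cite{X}. Step (b) uses a differential equation in the physical plane, which is the steady form of the Schwarz function equation \cite{H}. We need only that the Stokes multiplier of one parameter-free equation is nonzero. This follows from positivity of its series coefficients, a familiar device in the subject (compare \cite{HM}). Zeros of $\mu$ then come from a rotating phase.

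\section{Formulation of the Half Problem}

Fix a smooth function $\varpi\ge0$, supported in $(1,2)$, with integral one. For small $\eps$ let
\[
W_1=\int\varpi(\xi)\log\big[(1-\zeta e^{-\eps\xi})(1-\zeta^{-1}e^{-\eps\xi})\big]d\xi-\log\big[(1-p\zeta)(1-p/\zeta)\big].
\]
This is the potential of a source spread over a short piece of the axis, at a distance of order $\eps$ from the nose. Its restriction $g$ to the unit circle is real:
\begin{equation}\label{g}
g=\sum_{n\ge1}g_n\cos n\theta,\qquad g_n=-\frac2n\Big(\int\varpi(\xi)e^{-\eps n\xi}d\xi-p^n\Big).
\end{equation}
On $|\zeta|\ge1$, $\im\zeta\ge0$, the quotient $W_1'/z_0'$ is smooth up to the boundary and is $O(1/\eps)$. On the upper side of the real interval $(1,1/p)$, the Plemelj formula gives
\begin{equation}\label{plem}
\im W_1'=-\frac{\pi}{\eps\zeta}\,\varpi\Big(\frac{\log\zeta}{\eps}\Big)\le0 .
\end{equation}

\medskip
\noindent\textbf{Half Problem.} \emph{Find $f$ and $\mu\in\mathbb R$ such that}
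\begin{equation}\label{half}
\re f+\mu g=\sigma\,\Pi\kappa[f]\quad\text{on }|\zeta|=1 .
\end{equation}

For a solution, let $R$ be the unit normal $n$ written as a complex number, and let
\[
q=1+\frac{2(W_0'+\mu W_1')}{z'} .
\]
The function $q$ is analytic in the upper half of the flow domain. It is real on the axis, except on the source.

\begin{lemma}\label{Lode}
Along $\Gamma$, with $\partial_z$ denoting the tangential derivative,
\begin{equation}\label{ode}
2\sigma R_{zz}+R^{-2}=q .
\end{equation}
\end{lemma}

\begin{proof}
Let $l$ be arclength and $T=iR$ the unit tangent. Then $\partial_z=\bar T\partial_l$ and $R_l=\kappa T$, so $R_z=\kappa$ and $R_{zz}=\kappa_l\bar T$. The function $W=W_0+\mu W_1$ is real on $\Gamma$, and $\re z+W=\sigma\kappa+\text{const}$. Differentiating gives
\[
\tfrac12(T+\bar T)+W_zT=\sigma\kappa_l .
\]
Multiply by $2\bar T$ and use $\bar T^2=-R^{-2}$.
\end{proof}

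For $f=0$ and $\sigma=\mu=0$, this shows that $R_0$ is the normal of the Taylor--Saffman bubble.

\begin{lemma}\label{Lsign}
Suppose that $R$ and $R_z$ continue from the nose along the upper side of the axis to a point $x_a$ beyond the source, as a solution of \eqref{ode} with $\re R>0$. If $\mu=0$, then $R$ is real on this interval. If $\mu\ne0$, then $\im R(x_a)$ and $\im R_z(x_a)$ both have the sign of $-\mu$.
\end{lemma}

\begin{proof}
At the nose $R=1$ and $R_z=\kappa$ are real. So $w=\im R$ has zero initial data, and it solves
\[
\sigma w''=\frac{\re R}{|R|^4}\,w+\frac12\im q .
\]
The coefficient of $w$ is positive. By \eqref{plem}, $\im q$ is $-\mu$ times a nonnegative function that is not identically zero. The claim follows by iterating the corresponding Volterra equation.
\end{proof}

\section{Solution to the Half Problem}

In this section $p$ and $\beta$ range over $[0,1-\eta]$, and primes on functions of $\theta$ denote $\partial_\theta$.

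\subsection{The linearized equation}
The derivative at $f=0$ of $\re f-\sigma\Pi\kappa[f]$ is
\[
Lf=\Pi\re Pf,\qquad Pf=f+\eps^2\big(h^{-1}f''+Bf'\big),\qquad h=\Big|\frac{dz_0}{d\zeta}\Big|\,\zeta\frac{dz_0}{d\zeta},
\]
where $B$ is a smooth function independent of $\eps$. On the circle, $\zeta\,dz_0/d\zeta=G+\beta\bar G$ with $G=(\zeta-p^2\bar\zeta)/|1-p^2\zeta^2|^2$. Hence
\begin{equation}\label{h}
\re h=h_1\cos\theta,\qquad\im h=h_2\sin\theta,
\end{equation}
with $h_1$ and $h_2$ smooth and positive.

A function $f\in X^2$ has only negative frequencies, and the coefficients of $P$ are smooth. Therefore
\begin{equation}\label{hankel}
\text{the part of $Pf$ with frequencies $\ge0$ has norm $O(\eps^2\norm f)$.}
\end{equation}
In particular $\norm{Pf}\lesssim\norm{Lf}+\eps^2\norm f$. We write $\norm f_\eps=\norm f+\norm{\eps^2f''}$, and we note that $\norm{\eps f'}\le\norm f_\eps$.

\begin{lemma}\label{Lsub}
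For small $\eps$ and $f\in X^2$, we have $\norm f_\eps\lesssim\eps^{-1/2}\norm{Lf}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\eps\to0$, $\norm f_\eps=1$ and $\norm{Lf}=o(\eps^{1/2})$. Then $F=\eps^2f''+hf$ satisfies $\norm F=o(\eps^{1/2})$, and consequently $\norm f\gtrsim1$. Integration by parts gives
\begin{equation}\label{comm}
\im\int F\bar f\sin\theta=\int h_2\sin^2\theta\,|f|^2-\eps^2\im\int f'\bar f\cos\theta .
\end{equation}
The last term is $O(\eps)$. Hence $\norm{f\sin\theta}^2=O(\eps)$, and the left side of \eqref{comm} is $o(\eps)$.

Let $\varrho$ be a cutoff that equals one near $\theta=\pi$ and is supported where $\cos\theta<0$. We have
\[
\re\int F\bar f\varrho^2=-\norm{\eps(\varrho f)'}^2+\int\varrho^2|f|^2\re h+O(\eps^2),
\]
so $\norm{\varrho f}\to0$. Thus $f$ concentrates at $\theta=0$, and $\norm{(1-\cos\theta)f}\to0$. The same identity with $\varrho=1$ gives
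\[
\norm{\eps f'}^2=h(0)\norm f^2+o(1)\gtrsim1 .
\]
By H\"older's inequality,
\[
1\lesssim\sum(\eps n)^2c_n^2\le\Big(\sum\eps n\,c_n^2\Big)^{2/3}\Big(\sum(\eps n)^4c_n^2\Big)^{1/3}.
\]
It follows that
\[
-\eps\im\int f'\bar f\cos\theta=2\pi\sum\eps n\,c_n^2+o(1)\gtrsim1 .
\]
So the right side of \eqref{comm} is $\gtrsim\eps$, which is a contradiction.
\end{proof}

\begin{lemma}\label{Linv}
For small $\eps$, the map $(f,\mu)\mapsto Lf+\mu g$ is an isomorphism from $X^2\times\mathbb R$ onto $Y^0$, and
\[
\norm f_\eps+|\mu|\lesssim\eps^{-5/4}\norm{Lf+\mu g}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\int_0^\theta h^{1/2}d\theta$ and $k=h(0)^{1/2}>0$. By \eqref{h}, $\im\Theta\gtrsim\theta^2$ near $\theta=0$. Let
\[
v=v_0(\theta)\,e^{i\Theta/\eps}.
\]
Here $v_0$ solves the first WKB transport equation for the transpose $P^t$, has $v_0(0)=1$, and is cut off to a fixed small neighborhood of $0$. Then
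\[
\norm v\lesssim\eps^{1/4},\qquad\norm{P^tv}\lesssim\eps^{9/4}.
\]
Since $\Theta-k\theta=O(\theta^2)$, we also have $\norm{(\eps^{1/2}(-i\partial_\theta-k/\eps))^jv}\le C_j\eps^{1/4}$ for every $j$. By the Cauchy--Schwarz inequality, the Fourier coefficients of $v$ satisfy
\begin{equation}\label{packet}
\sum_n\big(1+\eps^{1/2}|n-k/\eps|\big)^j|\hat v_n|\le C_j .
\end{equation}

In particular, the part of $v$ with frequencies $\le0$ is smaller than any power of $\eps$. Together with \eqref{hankel}, this gives
\[
\int(Lf)\,v=\frac12\int f\,P^tv+O(\eps^{9/4}\norm f_\eps)=O(\eps^{9/4}\norm f_\eps).
\]
From \eqref{g}, \eqref{packet} and $\sum\hat v_n=v(0)=1$ we get
\[
\int gv=-\frac{2\pi\eps}{k}\int\varpi(\xi)e^{-k\xi}d\xi+O(\eps^{3/2}).
\]
Hence
\[
\eps|\mu|\lesssim\eps^{1/4}\norm{Lf+\mu g}+\eps^{9/4}\norm f_\eps .
\]
Lemma \ref{Lsub} and $\norm g\lesssim1$ give $\norm f_\eps\lesssim\eps^{-1/2}(\norm{Lf+\mu g}+|\mu|)$. The two inequalities imply the stated estimate.

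Up to a compact operator and a constant factor, $L$ is $f\mapsto\Pi\re(h^{-1}f'')$. This is a Toeplitz operator with nonvanishing symbol, composed with the isomorphism $\partial_\theta^2$, so it is Fredholm. Its index does not change as $p$ and $\beta$ are moved to zero. There $h=\zeta$ and the operator is
\[
f\mapsto-\sum n^2c_n\cos(n+1)\theta,
\]
which has index $-1$. So the map in the lemma has index zero, and it is injective.
\end{proof}

\subsection{Existence of a solution}

\begin{theorem}\label{Thalf}
Let $s\ge2$ be an integer. For small $\eps$, the Half Problem has a solution $(f,\mu)\in X^{s+2}\times\mathbb R$, continuous in $(p,\beta,\eps)$, with $\norm f_{H^{s+2}}\lesssim\eps^2$ and $|\mu|\le\eps^s$.
\end{theorem}

\begin{proof}
The map $f\mapsto\re f$ is an isomorphism from $X^j$ onto $Y^j$ for each $j$. Define $f_0=0$ and $\re f_{j+1}=\sigma\Pi\kappa[f_j]$. By induction, $f_j=O(\sigma)$ and $f_{j+1}-f_j=O(\sigma^{j+1})$ in every Sobolev space. So $f_j$ satisfies \eqref{main} with error $O(\sigma^{j+1})$.

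Let $L_j$ be the linearization at $f_j$. Then $\norm{(L_j-L)f}\lesssim\eps^2\norm f_\eps$, so Lemma \ref{Linv} holds for $L_j$. Ellipticity gives
\[
\norm f_{H^{r+2}}\lesssim\eps^{-2}\big(\norm{L_jf}_{H^r}+\norm f_{H^{r+1}}\big),
\]
and $\norm g_{H^r}\lesssim\eps^{-r}$. Hence $(f,\mu)\mapsto L_jf+\mu g$ has an inverse from $Y^s$ to $X^{s+2}\times\mathbb R$ of norm $O(\eps^{-k_s})$, where $k_s$ depends only on $s$.

The map $f\mapsto\kappa[f]$ is smooth from a fixed neighborhood of $0$ in $X^{s+2}$ to $H^s$. Take $j$ so large that $2j\ge2k_s+s+2$. The contraction mapping theorem then applies in the ball of radius $\eps^{k_s+s+1}$ about $(f_j,0)$. The fixed point depends continuously on the parameters.
\end{proof}

\section{Selection of the Bubble Speed: Analysis near $\zeta=\zeta_c$}

Let $(p,\beta)\in\mathcal P_\eta$, and let $(f,\mu)$ be any solution of \eqref{half} with
\begin{equation}\label{hyp}
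\norm f_{H^s}\le C_1\eps^2,\qquad|\mu|\le\eps^s .
\end{equation}
The integer $s$ is fixed below, and constants may depend on $C_1$. We assume that $J/\eps$ is large. Since $J\lesssim1$, this makes $\eps$ small.

\subsection{Derivation of the equation}
By Lemma \ref{LA1} of the appendix, $\chi$ is a coordinate on a part of the flow domain that corresponds to
\[
\D=\{\chi:\ 0\le\re\chi<K,\ \ 0\le\im\chi\le\gamma(\re\chi)\}.
\]
The top of $\D$ is an arc of the bubble, the bottom is a piece of the axis, and $\chi_c$ lies on the right edge. We introduce
\[
t=\frac{\chi-\chi_c}{\eps},\qquad R=R_0(1+\psi),
\]
and regard $\D$ as a subset of the $t$ plane. On it $|t|\lesssim1/\eps$.

Write $z'=z_0'(1+e_1)$ and $q=q_0(1+e_2+e_3)$, where
\begin{equation}\label{es}
e_1=\frac{f'}{z_0'},\qquad e_2=\frac{(1-q_0)e_1}{q_0(1+e_1)},\qquad e_3=\frac{2\mu W_1'}{q_0z'} .
\end{equation}
Since $dz=\eps R_0^{3/2}(1+e_1)\,dt$, equation \eqref{ode} becomes
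\begin{equation}\label{psi}
\psi_{tt}+a\psi_t+b(1+\psi)=\tfrac12(1+e_1)^2\big[1+e_2+e_3-(1+\psi)^{-2}\big],
\end{equation}
where
\[
\ell=\partial_t\log R_0,\qquad \ell_1=\partial_t\log(1+e_1),\qquad a=\tfrac12\ell-\ell_1,\qquad b=\ell_t-\tfrac12\ell^2-\ell\ell_1 .
\]
By Lemma \ref{LA2}, for $|t|\ge1$ and $k\le s-4$,
\begin{equation}\label{sym}
\begin{gathered}
|\partial_t^ka|\lesssim|t|^{-1-k},\qquad|\partial_t^kb|\lesssim|t|^{-2-k},\qquad|e_3|\lesssim\eps^{s-6},\\
|\partial_t^ke_1|+|\partial_t^ke_2|\lesssim\eps^{10/7}|t|^{-4/7-k}\lesssim|t|^{-2-k}.
\end{gathered}
\end{equation}
Moreover $|a|\le C_0/|t|$ for large $|t|$, where $C_0$ depends only on $\eta$. We fix $N$ with $2N\ge C_0+1$, and we take $s\ge4N+12$.

Equation \eqref{psi} without $e_3$ can be written as $\psi=\Phi(\psi)$, where
\[
1+\Phi(\psi)=\Big(1+e_2-2(1+e_1)^{-2}\big[\psi_{tt}+a\psi_t+b(1+\psi)\big]\Big)^{-1/2}.
\]
Put $\psi_0=0$ and $\psi_{j+1}=\Phi(\psi_j)$. Let $M$ be a large constant. Induction with \eqref{sym} gives
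\[
\partial_t^k(\psi_{j+1}-\psi_j)=O(|t|^{-2j-2-k})\quad\text{for }|t|\ge M,\ \ 2j+k\le2N+2 .
\]
So $\psi_N=O(|t|^{-2})$, and $\psi_N$ satisfies \eqref{psi} with error $O(|t|^{-2N-2})$. It is real on the axis. A function $\psi=\psi_N+u$ with small $u$ solves \eqref{psi} exactly when $u$ solves an equation of the form
\begin{equation}\label{u}
u_{tt}-u=-au_t+O(|t|^{-2})u+O(u^2)+O(|t|^{-2N-2}).
\end{equation}

Fix $0<\alpha\le1$, depending only on $\eta$, with $\alpha J\le K/2$. Let
\[
t_a=-(\alpha+i)J/\eps,\qquad\Sigma=\{t\in[0,t_a]:\re t\le-M\}.
\]
The point $t_a$ lies on the axis, beyond the source. Because $\gamma$ is concave, $\Sigma\subset\D$.

\subsection{Leading inner problem analysis}
Let $J/\eps\to\infty$ with $t$ bounded. By \eqref{local}, $\ell\to-2/(7t)$ together with its derivatives. By \eqref{sym}, the $e_j$ tend to zero. So \eqref{psi} tends to
\begin{equation}\label{inner}
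\mathcal L(1+\Psi)=\tfrac12\big[1-(1+\Psi)^{-2}\big],\qquad\mathcal L=\partial_t^2-\frac1{7t}\partial_t+\frac{12}{49t^2}.
\end{equation}

\begin{lemma}\label{Linner}
For large $M_0$, equation \eqref{inner} has an analytic solution $\Psi^+$ on
\[
\mathcal S=\{\im t\ge M_0-2|\re t|/\alpha\}
\]
such that
\begin{equation}\label{match}
\Psi^+-\frac{12}{49t^2}\ \text{ and its derivative are }O(|t|^{-3}).
\end{equation}
Any solution satisfying \eqref{match} as $\im t\to+\infty$ on one vertical line equals $\Psi^+$.

Let $\Psi^-(t)=\Psi^+(-t)$ and $Y_*=(-t)^{-1/14}(\Psi^+-\Psi^-)$. There is a purely imaginary constant $S\ne0$ such that $Y_*$ and $Y_*'$ are both $Se^t(1+O(1/t))$ as $t\to\infty$ in the sector $|\im t|\le-\re t/\alpha$. For large negative $t$, $\Psi^+(t)$ is not real.
\end{lemma}

\begin{proof}
Put $\Psi=12/(49t^2)+t^{1/14}w$. The first derivative drops out, and
\[
w''-w=H(t,w)=O(|t|^{-4-1/14})+O(|t|^{-2})w+O(|t|^{1/14}w^2).
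\]
Consider the integral equation
\[
w(t)=-\int_t^{t+i\infty}\sinh(t-t')\,H(t',w(t'))\,dt' .
\]
The kernel is bounded. The path stays in $\mathcal S$, and $|t'|\gtrsim|t|$ on it. For large $M_0$ we therefore have a contraction on a ball of analytic functions with $w=O(|t|^{-3-1/14})$. A solution satisfying \eqref{match} on a vertical half-line solves the same integral equation there, which gives uniqueness.

Equation \eqref{inner} is invariant under $t\mapsto-t$ and under conjugation. By uniqueness, $\Psi^-(t)=\overline{\Psi^+(\bar t)}$. In the left component of $\mathcal S\cap(-\mathcal S)$, the function $Y_*$ tends to zero and solves an equation
\[
Y_*''=(1+O(t^{-2}))Y_* .
\]
Such an equation has solutions asymptotic to $e^{t}$ and $e^{-t}$ in the stated sector, with relative error $O(1/t)$, and the same holds for their derivatives \cite[Ch.~6, \S11]{O}. So $Y_*$ is a multiple $S$ of the first one. On the negative axis $\Psi^+-\Psi^-=2i\im\Psi^+$, so $S$ is purely imaginary.

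Suppose that $S=0$. Then $\Psi^+=\Psi^-$ on the left component and, after $t\mapsto-t$, on the right one too. The two functions glue to an even function that is analytic near $\infty$ and vanishes there. Hence $1+\Psi=\sum_{k\ge0}a_kt^{-2k}$ converges for large $t$, with $a_0=1$. Now
\[
1+\Psi=\big(1-2\mathcal L(1+\Psi)\big)^{-1/2},\qquad
\mathcal Lt^{-2k}=\Big(2k(2k+1)+\frac{2k}7+\frac{12}{49}\Big)t^{-2k-2},
\]
and the Taylor coefficients of $(1-2x)^{-1/2}=1+x+\cdots$ are positive. By induction, $a_{k+1}\ge(4k^2+\frac{12}{49})a_k>0$. So the series diverges, which is a contradiction.
\end{proof}

\subsection{Full problem analysis}
The segment $\Sigma$ is the common boundary of
\begin{align*}
\D^+&=\{t\in\D:\ \re t\le-M,\ \ \im t\ge\re t/\alpha\},\\
\D^-&=\{t\in\D:\ \re t\le-M,\ \ \im t\le\re t/\alpha\}.
\end{align*}
We construct one solution on each of these sets.

\begin{lemma}\label{Lplus}
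The function $\psi$ extends from the bubble to a solution $\psi^+$ of \eqref{psi} on $\D^+$, analytic in the interior, and $u=\psi^+-\psi_N$ satisfies
\begin{equation}\label{bound}
|u|+|u_t|\lesssim|t|^{-2N-1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Initial data.} On the unit circle, $\partial_t$ is $\eps\partial_\theta$ times a smooth function. There $a=O(\eps)$, while $b$, $e_1$, $e_2$ and $\psi$ are $O(\eps^2)$, together with their $\theta$ derivatives up to order $2N+4$. So $\Phi$ is Lipschitz from $C^{k+2}$ to $C^k$ near $\psi$, with constant $O(\eps^2)$. By Lemma \ref{Lode}, $\psi-\Phi(\psi)$ is controlled by $e_3$, whose $C^k$ norm is $O(\eps^{s-1-k})$. Induction gives $\psi-\psi_N=O(\eps^{2N+2})$ in $C^1$. Hence $|u|+|u_t|\lesssim|t|^{-2N-2}$ on the top of $\D^+$.

\emph{Continuation.} We solve \eqref{u} downward along each vertical line. The equation $u_{tt}=u$ conserves $E=(|u|^2+|u_t|^2)^{1/2}$ on such lines. So, as long as $|t|E$ is small,
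\[
\Big|\frac{dE}{d\im t}\Big|\le\frac{C_0+1}{|t|}E+C|t|^{-2N-2}.
\]
If $t'$ lies above $t$ in $\D^+$, then
\begin{equation}\label{path}
|t'|\gtrsim|t|,\qquad\int_t^{t'}\frac{|d\tau|}{|\tau|}\le\log\frac{|t'|}{|t|}+C .
\end{equation}
Gronwall's inequality gives
\[
E(t)\lesssim|t|^{-2N-2}+\int\Big(\frac{|t'|}{|t|}\Big)^{C_0+1}|t'|^{-2N-2}\,|dt'|\lesssim|t|^{-2N-1},
\]
because $2N\ge C_0+1$. For large $M$ this keeps $|t|E$ small, so the solution exists on the whole line.

\emph{Analyticity.} Write \eqref{psi} as $\mathbf y_t=F(t,\mathbf y)$ with $\mathbf y=(\psi,\psi_t)$, and put $t=t_1+it_2$. By construction $\partial_{t_2}\mathbf y=iF$. Since $F$ is analytic in $t$, the defect $\mathbf d=\partial_{t_1}\mathbf y-F$ satisfies $\partial_{t_2}\mathbf d=iF_{\mathbf y}\mathbf d$. It vanishes on the top of $\D^+$, because \eqref{psi} holds along that curve. So $\mathbf d=0$. Thus $\mathbf y$ satisfies the Cauchy--Riemann equations, and \eqref{psi} holds along every curve in $\D^+$, including the axis.
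\end{proof}

\begin{lemma}\label{Lminus}
There is a solution $\psi^-$ of \eqref{psi} on $\D^-$ that is real on the axis, has $\psi^-(t_a)=\re\psi^+(t_a)$, and for which $u=\psi^--\psi_N$ satisfies \eqref{bound}.
\end{lemma}

\begin{proof}
The bottom of $\D^-$ is an interval of the axis on which $|t|\asymp J/\eps$ and the coefficients of \eqref{psi} are real. On it we solve \eqref{u} with the value $\re\psi^+-\psi_N$ at $t_a$ and the value zero at the other end. The Dirichlet problem for $u_{tt}-u$ has an inverse from $L^\infty$ to $W^{1,\infty}$ that is bounded uniformly on intervals of length at least one. A contraction argument gives a real solution satisfying \eqref{bound}.

We continue this solution upward along vertical lines. Here \eqref{path} holds for $t'$ below $t$, so the last two steps of the preceding proof apply.
\end{proof}

\begin{theorem}\label{Tsign}
Let $0<\delta<\frac12$. Assume \eqref{hyp}. If $J/\eps$ is large enough and $\mathcal N$ has distance at least $\delta$ from the integers, then $\mu\ne0$, and $\mu$ has the sign of $\im S\cdot\sin\pi\mathcal N$.
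\end{theorem}

\begin{proof}
It suffices to consider a sequence of solutions with $J/\eps\to\infty$.

\emph{The inner limit.} By Lemma \ref{LA1}, the sets $\D^\pm$ exhaust the two parts of $\{\re t\le-M\}$ above and below the ray $\im t=\re t/\alpha$. By \eqref{bound}, every subsequence of $\psi^\pm$ has a further subsequence that converges locally in $C^1$. The limit solves \eqref{inner} and satisfies \eqref{match}. By the uniqueness in Lemma \ref{Linner}, $\psi^\pm\to\Psi^\pm$.

On $\Sigma$ put
\[
\Delta=\psi^+-\psi^-,\qquad Y=R_0^{1/4}(1+e_1)^{-1/2}\Delta,\qquad A=e^{-t}(Y+Y_t).
\]
The logarithmic derivative of the factor multiplying $\Delta$ is $a/2$. Subtracting the two copies of \eqref{psi} therefore gives
\begin{equation}\label{Y}
Y_{tt}=(1+\mathcal V)Y,\qquad\mathcal V=O(|t|^{-2}).
\end{equation}
By \eqref{local}, for bounded $t$ this factor is $C_*(-t)^{-1/14}(1+o(1))$. The constant $C_*$ depends on the parameters, and $\arg C_*=\pi\vartheta-\pi/2$. By Lemma \ref{Linner}, for each fixed large $t$ on the ray,
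\begin{equation}\label{Ain}
A(t)=2C_*S\big(1+O(1/|t|)+o(1)\big).
\end{equation}
In particular $Y\not\equiv0$.

\emph{The values at $t_a$.} Let $v=\im\psi^+$ on the axis, where $R_0>0$ and $a$, $\ell$, $e_1$ are real. By Lemma \ref{Lsign}, at $t_a$ the numbers $v$ and $v_t+\ell v$ both have the sign of $-\mu$, and both vanish if $\mu=0$. At that point $\Delta=iv$, and $\im(Y+Y_t)$ is a positive multiple of
\[
v_t+\big(1+\tfrac12a\big)v=(v_t+\ell v)+\big(1+\tfrac12a-\ell\big)v .
\]
Since $a$ and $\ell$ are $o(1)$ there, we obtain at $t_a$
\begin{equation}\label{sg}
\operatorname{sgn}\im(Y+Y_t)=-\operatorname{sgn}\mu,\qquad|Y|\le2|Y+Y_t| .
\end{equation}
As $Y\not\equiv0$, it follows that $A(t_a)\ne0$.

\emph{Transport along $\Sigma$.} Let $\rho=(Y-Y_t)/(Y+Y_t)$. Then $|\rho(t_a)|\le5$, and \eqref{Y} gives
\[
\rho_t=-2\rho-\tfrac12\mathcal V(1+\rho)^2,\qquad A_t=\tfrac12\mathcal V(1+\rho)A .
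\]
From $t_a$ toward the origin, $\re t$ increases at a fixed rate. So, while $|t|$ exceeds a large constant, $|\rho|$ is decreasing whenever it equals $5$. Hence $|\rho|\le5$ there, and
\[
A(t_a)=A(t)\big(1+O(1/|t|)\big).
\]
We combine this with \eqref{Ain} and then let $|t|\to\infty$. The result is
\[
(Y+Y_t)(t_a)=2C_*Se^{t_a}(1+o(1)).
\]
Since $S=i\im S$ and $\im t_a=-J/\eps$, the number $C_*Se^{t_a}$ is a positive multiple of
\[
\im S\cdot e^{i(\pi\vartheta-J/\eps)}=\im S\cdot e^{-i\pi\mathcal N}.
\]
The theorem now follows from \eqref{sg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take the solution of Theorem \ref{Thalf}, and restrict the path to a piece that joins $\mathcal N=n-\delta$ to $\mathcal N=n+\delta$ within this range. By Theorem \ref{Tsign}, the continuous function $\mu$ has opposite signs at the two ends. At a zero of $\mu$, $f$ solves \eqref{main}. This proves (1).

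For (2), equation \eqref{main} and the smallness of $f$ in $H^{s+2}$ give $\norm f_{H^s}\lesssim\sigma$. So \eqref{hyp} holds with $\mu=0$, and Theorem \ref{Tsign} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(1) Multiplying lengths by $2p/\pi$ gives the channel $|y|<1$. Surface tension $\sigma$ in this channel corresponds to $\eps=\pi\sqrt\sigma/(2p)$. By \eqref{Jwall},
\[
\mathcal N=\frac{\beta^{3/4}}{\pi\sqrt\sigma}-\frac47 .
\]
The solution of the Half Problem now encloses the area
\[
\frac4\pi(1-\beta^2)\artanh p^2+O(\sigma).
\]
Choose $0<p_1<p_2<1$ with $\frac4\pi\artanh p_1^2<\mathcal A<\frac4\pi\artanh p_2^2$. Consider the rectangle $p_1\le p\le p_2$, $|\mathcal N-n|\le\delta$. If $n^2\sigma$ is small, then $\beta$ is small on it, and it lies in a fixed $\mathcal P_\eta$. The area minus $\mathcal A$ has opposite signs on the sides $p=p_1$ and $p=p_2$. By Theorem \ref{Tsign}, $\mu$ has opposite signs on the other two sides. The Poincar\'e--Miranda theorem gives a common zero.

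(2) Take $p=0$ and let $\beta$ vary in $(0,\frac12]$. By \eqref{Jplane}, $J$ is continuous and $J\asymp\beta^{1/4}$, so Theorem \ref{T1}(1) applies when $n^2\sigma$ is small. The bubble is not a circle, because a circle has $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\beta>0$ and $\beta\ne p^2$. Keep $p$ and $\beta$ fixed and let $\sigma$ decrease to zero. Then $\mathcal N\to\infty$, and Theorem \ref{T1}(1) gives a sequence of bubbles with $f\to0$ in $H^s$. Since $s$ is arbitrary, a diagonal sequence converges in $C^\infty$. A second diagonal argument covers $\beta=0$ and $\beta=p^2$.

Now suppose that a bubble with $\beta<0$ is a limit. As above, \eqref{hyp} holds along the sequence, with $\mu=0$. By Lemma \ref{LA3}, the turning point lies on the axis, which is now the line $\im t=0$, and \eqref{sym} holds. The proof of Lemma \ref{Lplus} applies on $\D^+=\D\cap\{\re t\le-M\}$, and $\psi^+\to\Psi^+$ as before. By Lemma \ref{Lsign}, $\psi^+$ is real on the axis. So $\Psi^+$ is real for large negative $t$, contrary to Lemma \ref{Linner}.
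\end{proof}

\section{Conclusion and Discussion}

We have shown that small surface tension selects a discrete family of bubbles, both in a channel and in an unbounded cell. The speeds obey explicit quantization rules. In the channel, the rule for $U$ near $2V$ does not depend on the area. The Taylor--Saffman bubbles with $U>2V$ are not smooth limits of symmetric bubbles with surface tension.

The result also applies to the two-phase Muskat problem in the plane. Let the inner and outer fluids have viscosities $\nu_i$ and $\nu_o$, let the permeability be one, and let $\mathcal G>0$ be the buoyancy per unit volume. In a steadily rising bubble the inner fluid moves rigidly, and the pressure jump condition becomes
\[
\big[(\nu_o-\nu_i)U+\mathcal G\big]x+\nu_oU\phi_1=\mathcal T\kappa+\text{const}.
\]
Here $\mathcal T$ is the surface tension, and $\phi_1\sim-x$ is the potential of unit flow past the bubble. After a change of length scale this is \eqref{main} with $p=0$, provided that
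\[
U=\frac{(1-\beta)\mathcal G}{(1+\beta)\nu_o+(1-\beta)\nu_i}.
\]
So, for all positive values of the physical constants, there are infinitely many non-circular steadily rising bubbles.

Some questions are not settled here. We treat only indices $n\ge n_0$. We do not prove that there is exactly one bubble for each index, and we do not study stability. We also do not reach the strongly deformed, non-convex shapes computed in \cite{GLM}.

\section{Appendix A: Properties of the function $\chi$}

We use $z_0=x+iy$ as the coordinate. Let $\Omega_1$ and $\Omega_2$ be the closed parts of the Taylor--Saffman flow domain in the first and second quadrants. On the boundary of $\Omega_1$, the interval $0<m<1$ is the axis, $-p^2<m<0$ is the wall, and $-1<m<-p^2$ is the line $x=0$.

Let $\Lambda$ be the part of $x=0$ on which $q_0<0$. We continue $R_0$ and $\chi$ from $\Omega_1$ to $\Omega_2$ across $\Lambda$. By \eqref{mq},
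\[
\arg R_0\in[0,\pi/2]\ \text{ in }\Omega_1,\qquad\arg R_0\in[\pi/2,\pi]\ \text{ in }\Omega_2 .
\]
The level curves of $\re\chi$, parametrized by $\im\chi$, are the trajectories of
\begin{equation}\label{flow}
\dot z_0=iR_0^{3/2}.
\end{equation}
This field has the following properties.
\begin{itemize}
\item[(i)] Its argument lies in $[\pi/2,5\pi/4]$ in $\Omega_1$ and in $[5\pi/4,2\pi]$ in $\Omega_2$. It equals $5\pi/4$ where $q_0<0$.
\item[(ii)] On the bubble its normal component is $-\sin(\frac12\arg R_0)$, so it points into the bubble except at the nose.
\item[(iii)] A trajectory cannot stay forever in a compact subset of $\Omega_1$ or $\Omega_2$ without zeros of $q_0$, since $\im\chi$ is bounded on such a set.
\end{itemize}
By (i), a trajectory that enters $\Omega_2$ at height $y_0$ does not return to $\Omega_1$, and it stays in
\begin{equation}\label{box}
y\le y_0,\qquad-y_0\le x\le0 .
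\end{equation}
Along the upper half of the bubble, $d\chi=iR_0^{-1/2}dl$, and $\arg R_0$ increases from $0$ to $\pi$. So its image under $\chi$ is the graph of a bounded, increasing, concave function $\gamma$ with $\gamma(0)=0$.

\begin{lemma}\label{LA1}
Let $(p,\beta)\in\mathcal P_\eta$ and $J_*=\beta^{3/4}(\beta+p^2)^{-1/2}$. Then $K\asymp1$ and $J\asymp J_*$. The function $\chi$ has an analytic inverse on $\D$, which takes the bottom of $\D$ to the axis and the top to the bubble. For some $c>0$, the set $\D$ contains the half-disc $|\chi-\chi_c|\le cJ$, $\re\chi<K$. On this half-disc,
\begin{equation}\label{local}
R_0=C_c(\chi_c-\chi)^{-2/7}\Big(1+O\big(|(\chi-\chi_c)/J|^{4/7}\big)\Big),\qquad\arg C_c=4\pi\vartheta-2\pi,
\end{equation}
and this expansion may be differentiated.
\end{lemma}

\begin{proof}
\emph{The boundary of $\Omega_1$.} On the axis, $\chi$ is real and increases from $0$ to $\infty$.

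If $\beta<p^2$, then along the wall away from $\zeta_c$ we have $d\chi>0$ to the right and $d\chi\in e^{i\pi/4}\mathbb R_+$ to the left. If $\beta>p^2$, then $\re\chi=K$ on $x=0$ above $\zeta_c$, and $\re\chi$ increases along the wall to the right. In both cases $\re\chi\ge K$ on the wall and on the part of $x=0$ above $\Lambda$.

At infinity, $\re\chi\to\infty$ if $p>0$, and $\re\chi=K+\beta^{3/4}x+o(1)$ if $p=0$. So for $K'<K$ the set $\{\re\chi\le K'\}\cap\Omega_1$ is compact and contains no zero of $q_0$.

\emph{Trajectories.} By (i)--(iii), a backward trajectory from a point of $\Omega_1$ with $\re\chi<K$ can leave $\Omega_1$ only through the axis. So $\re\chi\ge0$ and $\im\chi\ge0$ at such points.

A forward trajectory from a point of the axis with $0<\chi<K$ reaches either the bubble or $\Lambda$. In the second case it stays in the set \eqref{box}, which contains no zero of $q_0$. It cannot meet the negative axis, which is itself a trajectory. So it reaches the bubble. These trajectories define the inverse of $\chi$ on $\D$.

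\emph{The turning point.} Let $\eta_1>0$ be small, depending on $\eta$. For $|m+\beta|\le\eta_1\beta$ we have $|m|\asymp\beta$ and $|m+p^2|\asymp\beta+p^2$. By \eqref{chi},
\begin{equation}\label{near}
\chi-\chi_c=C'(m+\beta)^{7/4}\big(1+O(|m+\beta|/\beta)\big),\qquad|C'|\asymp J_*\beta^{-7/4},
\end{equation}
where the last factor is analytic in $m$.

Near $\zeta_c$, the set $\Omega_1$ corresponds to $\frac\pi4\le\arg(\chi-\chi_c)\le2\pi$ if $\beta<p^2$, and to $\frac{3\pi}4\le\arg(\chi-\chi_c)\le\frac{5\pi}2$ if $\beta>p^2$. In both cases $R_0>0$ on the side with the larger argument. So on the ray $\arg(\chi-\chi_c)=\pi$, the limit of $\arg R_0$ is $2\pi/7$ in the first case and $3\pi/7$ in the second. This gives \eqref{local} with $J_*$ in place of $J$.

Both sectors contain the directions from $\pi$ to $3\pi/2$. Points in these directions lie on trajectories from the axis, so $K>0$ and $J>0$. By \eqref{near}, these trajectories continue upward through a half-disc of radius comparable to $J_*$.

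\emph{Uniformity.} As $\beta\to0$, formulas \eqref{Jwall} and \eqref{Jplane} give $J\asymp J_*$. Integrating \eqref{chi} along the axis to $m=\beta$, and then along $|m|=\beta$, shows that $K$ tends to the positive value of \eqref{chi} at $m=\beta=0$. On the rest of $\mathcal P_\eta$ the bounds follow from continuity and compactness.
\end{proof}

\begin{lemma}\label{LA2}
Assume \eqref{hyp} and $J\ge\eps$, and let $X=\chi-\chi_c$. On $\D$, for $1\le k\le s-2$ and $0\le j\le s-3$,
\[
|\partial_\chi^k\log q_0|\lesssim|X|^{-k},\qquad|\partial_\chi^je_1|+|\partial_\chi^je_2|\lesssim\eps^2|X|^{-4/7-j}.
\]
If $|X|\ge\eps$, then also $|e_3|\lesssim\eps^{s-6}$.
\end{lemma}

\begin{proof}
With $\omega=1/\zeta$ we have
\[
m=\frac{\omega^2-p^2}{1-p^2\omega^2},\qquad\partial_{z_0}=-\frac{\omega^2-p^2}{1+\beta m}\,\partial_\omega .
\]
Put $\nu=(|m|+p^2)^{1/2}$, so that $|\omega|+p\lesssim\nu$. Let $F$ be analytic in $|\omega|<1$ and $C^k$ up to the boundary. By induction, $\partial_{z_0}^k(mF)$ is $m$ times a sum of terms, each a monomial of degree at least $k$ in $(\omega,p)$ times a bounded function and a derivative of $F$. Hence
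\[
|\partial_{z_0}^k(mF)|\lesssim|m|\nu^k\norm F_{C^k}.
\]
By \eqref{es}, both $e_1$ and $(m+\beta)e_2$ have the form $mF$, with $\norm F_{C^{s-3}}\lesssim\eps^2$. Put
\[
r=|m|+\beta,\qquad d=\frac{|m+\beta|^{7/4}}{r\nu}.
\]
Since $\partial_\chi=q_0^{-3/4}\partial_{z_0}$ and $r\ge|m+\beta|$, the chain rule gives
\begin{equation}\label{dbound}
|\partial_\chi^k\log q_0|\lesssim\frac{|m|}{r}\,d^{-k},\qquad
|\partial_\chi^je_1|+|\partial_\chi^je_2|\lesssim\frac{\eps^2|m|}{|m+\beta|}\,d^{-j}.
\end{equation}
It remains to compare $d$ with $|X|$. We use that $|X|$ and $J_*$ are bounded.

First consider a point of $\Omega_1$, or a point of $\Omega_2$ when $\beta>p^2$. In both cases $m=-\beta$ corresponds to $\zeta_c$. If $|m+\beta|\le\eta_1\beta$, then \eqref{near} gives
\[
|X|\asymp d,\qquad\frac{|m|}{|m+\beta|}\asymp\Big(\frac{J_*}{|X|}\Big)^{4/7},
\]
and the stated bounds follow. Otherwise $|m+\beta|\asymp r$ and $d\asymp r^{3/4}/\nu$. We integrate \eqref{chi} from $-\beta$ along the circle of radius $\beta$ to the imaginary axis, along that axis to radius $|m|$, and along the circle of radius $|m|$. A circle of radius $\xi$ contributes $O((\xi+\beta)^{3/4}(\xi+p^2)^{-1/2})$, which is $O(d)$ for both radii. The straight part contributes $O(d)$ if $|m|\ge\beta$, and $O(d\log(\beta/|m|))$ if $|m|<\beta$. Thus
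\[
|X|\lesssim d\log(2r/|m|).
\]
The factor $|m|/r$ in \eqref{dbound} absorbs every power of this logarithm, and the bounds follow again.

Next consider a point of $\D$ lying in $\Omega_2$ when $\beta<p^2$. By \eqref{chi} and the definition of $\mathcal P_\eta$, the value of $\re\chi$ at the top of $\Lambda$ exceeds $K$ by an amount bounded below. Since $|d\chi/dz_0|\le1$, the height $y_0$ in \eqref{box} stays a fixed distance below the wall. So $m$ stays a fixed distance from $[-p^2,0]$, and $d\gtrsim1\gtrsim|X|$.

Finally, $\beta\ge J_*^4\gtrsim\eps^4$. For $|X|\ge\eps$, the cases above give $|q_0|\gtrsim\eps^5$. Since $W_1'/z_0'=O(1/\eps)$, we get $|e_3|\lesssim|\mu|\eps^{-6}$.
\end{proof}

\begin{lemma}\label{LA3}
Let $\beta$ range over a compact subset of $(-1,0)$, and let $p\in\{0\}\cup[\eta,1-\eta]$. Then $\chi_c=K>0$, and $\chi$ has an analytic inverse on $\D$ with the same boundary correspondence as before. The set $\D$ contains a quarter-disc of fixed radius at $\chi_c$. Expansion \eqref{local} holds there with $J$ replaced by $1$ and $C_c>0$, and the derivative bounds of Lemma \ref{LA2} hold.
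\end{lemma}

\begin{proof}
The turning point is now a point $x_c$ of the axis. We have $q_0<0$ on the axis beyond $x_c$, on the wall, and on all of $x=0$. By (i), a trajectory starting on the axis before $x_c$ keeps $x<x_c$ and cannot reach the wall. If $p=0$, it stays below a fixed height, because $\arg q_0$ is close to $-\pi$ far away in $\Omega_1$. So it reaches the bubble or enters $\Omega_2$.

The function $Q=\re\chi+\im\chi$ has a constant value $K_2$ on $\Lambda$. Reflection in $\Lambda$ gives
\[
\re\chi(-\bar z_0)=K_2-\im\chi(z_0).
\]
On the positive axis $\im\chi\le0$. Hence $\re\chi\ge K_2$ on the negative axis, which contains the second zero of $q_0$.

In the interior of $\Omega_1$,
\[
\partial_yQ=\sqrt2\,|q_0|^{3/4}\cos\big(\tfrac34\arg q_0+\tfrac\pi4\big)>0,
\]
and $\partial_xQ<0$ where $\arg q_0$ is close to $-\pi$. Go up from $x_c$ to the wall, or to a large height if $p=0$, and then left to $\Lambda$. Along this path $Q$ increases, so $K<K_2$.

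Therefore the trajectories with $\re\chi<K$ stay away from the negative axis. By \eqref{box} and (iii), they reach the bubble. They fill a bounded set whose closure contains only one zero of $q_0$, namely the simple zero $x_c$. Near it $\chi-\chi_c$ is $(z_0-x_c)^{7/4}$ times a nonvanishing analytic function. The remaining assertions follow from this and compactness.
\end{proof}

\end{document}
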